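\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Self-intersections of shortest periodic geodesics]{Self-intersections of shortest periodic geodesics on a Riemannian surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian surface. By a theorem of Calabi and Cao, the shortest periodic geodesics on $M$ are simple if $M$ is a sphere of non-negative curvature. For general metrics this is false. We prove, with no assumption on the metric, that every shortest periodic geodesic is either simple or a figure eight, and that figure eights occur only on the sphere.

More generally, on a complete surface a periodic geodesic that does not meet any shorter one is either simple of index at most one, or a locally minimizing figure eight.

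We also prove that every geodesic net meets a periodic geodesic less than twice as long as the net. The factor two is optimal.
\end{abstract}

\maketitle

\section{Main results.}

\begin{Thm}\label{main}
Let $M$ be a closed Riemannian surface, and let $\gamma$ be any shortest periodic geodesic on $M$. Then $\gamma$ is either simple or a figure eight. If $M$ is not diffeomorphic to $S^2$, then $\gamma$ is simple.
\end{Thm}

Here and below surfaces are smooth, connected and without boundary, and periodic geodesics are non-constant. A periodic geodesic is a \emph{figure eight} if it passes through one point exactly twice and through every other point at most once.

E. Calabi and J. Cao proved that on a $2$-sphere of non-negative curvature every shortest periodic geodesic is simple ([CC]). A. Song proved that in closed manifolds of dimensions $3$ to $7$ the analogous statement needs no curvature assumption: an immersed closed minimal hypersurface of least area is embedded ([So]). In dimension two the assumption cannot just be dropped. On the well-known sphere with three long, slowly tapering legs the shortest periodic geodesic is a figure eight that surrounds two of the legs. This leaves the question of how complicated a shortest periodic geodesic on a surface can be. As far as we know, no bound for the number of its self-intersections valid for all metrics has been proven. Theorem \ref{main} answers the question.

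Bounds of this kind are known for the particular geodesics produced by variational constructions. S. Sabourau considered the shortest curve among the simple periodic geodesics of index at most one and the figure eights of index zero on a $2$-sphere, and estimated its length in terms of the area and of the diameter ([Sa]). O. Chodosh and C. Mantoulidis realized the $p$-widths of a closed surface by unions of periodic geodesics ([CM]), and J. Marx-Kuo, L. Sarnataro and D. Stryker bounded the index and the number of intersections of such min-max geodesics ([MSS]). In Theorem \ref{main} the geodesic is given in advance, and it may be degenerate.

We deduce Theorem \ref{main} from a local statement that does not require compactness.

\begin{Thm}\label{local}
Let $\gamma$ be a periodic geodesic on a complete Riemannian surface. Assume that no shorter periodic geodesic has a point in common with $\gamma$. Then one of the following holds:

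\noindent (i) $\gamma$ is simple, and its Morse index is at most one;

\noindent (ii) $\gamma$ is a figure eight, and it is a local minimum of the length in the $C^1$ topology.
\end{Thm}

In particular, the length studied in [Sa] always equals the length of a shortest periodic geodesic. So it obeys the bounds $4d$ ([NR], [Sa]) and $4\sqrt{2A}$ ([R]), where $d$ and $A$ are the diameter and the area of the sphere.

Here is the idea of the proof. On a sphere of area one the area enclosed by a loop is defined only modulo $1$. The assumption on $\gamma$ lets us choose a real value of this area for all loops shorter than $\gamma$, and this choice is additive when loops are cut and spliced. Colour the complement of $\gamma$ like a chessboard. If we could view $\gamma$ as the boundary of the black part and also as the reversed boundary of the white part, we would get two values differing by $1$. The curve $\gamma$ itself is just too long for this comparison. But if it has two crossings, we can shorten it at one of them while we resplice it at the other.

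Several ingredients come from earlier work. The trapping of loops in convex domains under Birkhoff's curve shortening is used as in C. Croke's paper [Cr]. Resolving self-intersections in order to construct shorter sweepouts is the method of [CC] and [So]. The fact that a stationary pair of loops on a surface consists of periodic geodesics was used in [CC], [NR] and [Sa].

The same method applies to geodesic nets. A \emph{geodesic net} is a finite connected embedded graph with at least one edge, whose edges are geodesic arcs with positive integer multiplicities, such that at each vertex the outgoing unit tangent vectors, counted with multiplicities, add up to zero. Its length is also counted with multiplicities.

\begin{Thm}\label{nets}
On a complete Riemannian surface every geodesic net of length $N$ has a point in common with a periodic geodesic of length less than $2N$. For each $c<2$ there is a Riemannian $2$-sphere with a geodesic net of some length $N$ and with no periodic geodesics of length at most $cN$.
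\end{Thm}

Finally, Theorem \ref{main} does not extend to geodesics that are only almost shortest.

\begin{Thm}\label{nogap}
For each integer $m\geq 2$ and each $\delta>0$ there is a Riemannian $2$-sphere that has a prime periodic geodesic with exactly $m-1$ double points, whose length is less than $1+\delta$ times the length of a shortest periodic geodesic.
\end{Thm}

\section{The area enclosed by a short loop.}

\noindent{\bf 2.1. Convex graphs.}
A \emph{convex graph} is a finite connected embedded graph $G$ with at least one edge, such that the edges are geodesic arcs and at each vertex the angles between cyclically consecutive half-edges are at most $\pi$. The components of $M\setminus G$ are its \emph{faces}. A sector between consecutive half-edges is a \emph{corner} if its angle is less than $\pi$.

The underlying graph of a geodesic net is convex, because vectors in an open half-plane cannot add up to zero. The image of a prime periodic geodesic is also a convex graph. Such a geodesic has finitely many self-intersections, they are transverse, and each edge is traversed once. (On a simple geodesic we place one vertex anywhere.)

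For a convex graph $G$ and a number $l>0$ we consider the condition
\begin{equation}\label{star}
\text{no periodic geodesic of length less than $l$ meets $G$.}\tag{$*$}
\end{equation}
In sections 2, 3 and 4 the surface $M$ is an oriented Riemannian $2$-sphere, and $G$ and $l$ satisfy \eqref{star}. We denote by $\omega$ the multiple of the area form with total integral $1$, and write $\omega(X)=\int_X\omega$. As $G$ is connected, all faces are open discs.

Each $x\in M$ is the center of a strongly convex ball $B_x$ such that $G\cap B_x$ is empty or is a union of radii with consecutive angles at most $\pi$. Each component of $B_x\setminus G$ is the whole ball or the intersection of at most two open half-balls, so it is convex. Fix $r>0$ such that each open ball of radius $r$ is a strongly convex disc contained in some $B_x$. We call these balls \emph{small}. They have the following property:

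\smallskip
\noindent (C) \emph{If a path in a small ball misses $G$, then so does the minimizing geodesic between its endpoints.}
\smallskip

\noindent{\bf 2.2. Curve shortening.}
Let $\Lambda$ be the space of continuous loops $[0,1]\to M$ of length less than $l$, with the topology of uniform convergence. Let $U\subset\Lambda$ be the open set of loops that are contained in a face or in a small ball.

\begin{Lem}\label{shorten}
For each compact $K\subset\Lambda$ there are an open set $O\supset K$ and a homotopy $h_t:O\to\Lambda$, $t\in[0,1]$, such that $h_0$ is the inclusion, $h_1(O)\subset U$, and $h_t(O\cap U)\subset U$ for all $t$.
\end{Lem}

\begin{proof}
By equicontinuity there is $n\geq3$ such that for $\alpha\in K$ all arcs $\alpha([\frac in,\frac{i+1}n])$ have diameter less than $r/4$. This condition defines an open set $O'\supset K$. For $\alpha\in O'$ and $t\in[0,1]$ replace the restriction of $\alpha$ to each interval $[\frac in,\frac{i+t}n]$ by the minimizing geodesic. This deforms $\alpha$ into a geodesic $n$-gon $P(\alpha)$ with sides of length at most $r/4$.

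Consider any such polygon $P$, with vertices $x_i$ and sides of lengths $d_i=\operatorname{dist}(x_i,x_{i+1})$. Move each $x_i$ by the distance $td_i/2$ towards $x_{i+1}$. The $i$th side of the new polygon has length at most $(1-\frac t2)d_i+\frac t2d_{i+1}\leq r/4$. Denote the polygon obtained for $t=1$ by $\mu(P)$.

In both deformations arcs lying in small balls are replaced by their chords. So the length does not increase, and a loop in a small ball stays in that ball. By (C), a loop in a face stays in that face.

Put $E(P)=\sum d_i^2$. Then
\[
E(\mu(P))\leq\sum\Big(\frac{d_i+d_{i+1}}2\Big)^2\leq E(P),
\]
and $E(\mu(P))=E(P)$ only if $P$ is constant or a periodic geodesic. The $n$-gons with sides at most $r/4$ form a compact set on which $\mu$ is continuous. Let $Q$ be a limit point of the sequence $\mu^j(P(\alpha))$. Since $E$ is monotone along this sequence, $E(\mu(Q))=E(Q)$. The length of $Q$ does not exceed that of $\alpha$. By \eqref{star}, $Q$ is constant or misses $G$, so $Q\in U$.

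Thus the increasing open sets $O_j=\{\alpha\in O':\mu^j(P(\alpha))\in U\}$ cover $O'$. Let $O$ be one of them that contains $K$, and let $h_t$ be the first deformation followed by $j$ copies of the second.
\end{proof}

\noindent{\bf 2.3. The function $S$.}
Let $\alpha$ be a rectifiable loop. Choose a point $x$ not on $\alpha$ and a primitive $\lambda$ of $\omega$ on $M\setminus\{x\}$, and put
\[
H(\alpha)=\int_\alpha\lambda\pmod 1 .
\]
Two such primitives differ by a closed form with integer periods, so $H(\alpha)\in\mathbb R/\mathbb Z$ is well defined. It is additive under concatenation. It is continuous on $\Lambda$, because line integrals of a smooth form are continuous under uniform convergence of curves of bounded length.

For each face or small ball $V$ fix a primitive $\lambda_V$ of $\omega$ on $V$.

\begin{Pro}\label{lift}
There is a continuous function $S:\Lambda\to\mathbb R$ such that $S\equiv H\pmod 1$, and such that $S(\alpha)=\int_\alpha\lambda_V$ whenever $\alpha$ lies in a face or a small ball $V$.
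\end{Pro}

\begin{proof}
Suppose that $\alpha$ lies in two different sets $V,V'$ of this kind. One of them is a small ball. By convexity and (C), the minimizing geodesics from $\alpha(0)$ to the points of $\alpha$ lie in $V\cap V'$. So $\alpha$ is contractible in $V\cap V'$, and $\int_\alpha\lambda_V=\int_\alpha\lambda_{V'}$. Hence $S_0(\alpha)=\int_\alpha\lambda_V$ is a well-defined continuous function on $U$. Taking $x\notin V$ in the definition of $H$, we see that $S_0\equiv H$.

By Lemma \ref{shorten}, each $\alpha\in\Lambda$ is joined to $U$ by a path in $\Lambda$. Lift $H$ to $\mathbb R$ along this path so that the lift equals $S_0$ at the end, and let $S(\alpha)$ be its initial value.

To check that this does not depend on the path, let $q:[0,1]\to\Lambda$ be a path with both ends in $U$. Apply Lemma \ref{shorten} to its image, and lift $(s,t)\mapsto H(h_t(q(s)))$ to a real function on the square. The three sides $s=0$, $t=1$, $s=1$ are mapped into $U$. On their union the lift differs from $S_0$ by a continuous integer-valued function, that is, by a constant. Therefore the increment of the lift along $q$ equals $S_0(q(1))-S_0(q(0))$, as required.

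Finally, apply Lemma \ref{shorten} to $K=\{\alpha\}$. The homotopy $H\circ h_t$ has a continuous lift to $\mathbb R$ that ends at $S_0\circ h_1$. This lift starts at $S|_O$, so $S$ is continuous near $\alpha$.
\end{proof}

Along a path in $\Lambda$ the increment of $S$ equals the increment of any continuous lift of $H$. This has two consequences.

\smallskip
\noindent (a) $S$ does not change under monotone reparametrization or under a change of the starting point. It vanishes on a loop that follows a path and then returns along the same path.

\noindent (b) Suppose that $\alpha,\alpha'\in\Lambda$ agree outside the interior of a closed interval $I$, and both map $I$ into a small ball $V$. Then
\[
S(\alpha')-S(\alpha)=\int_{\alpha'|_I}\lambda_V-\int_{\alpha|_I}\lambda_V .
\]

\noindent Indeed, in (a) the function $H$ is constant along the obvious homotopies, which do not increase the length. For (b), straighten both arcs gradually to their common chord, as in the proof of Lemma \ref{shorten}. The moving arc stays in $V$, and $H$ changes by the change of the integral of $\lambda_V$ over it.

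\medskip
\noindent{\bf 2.4. Boundaries of faces.}
For a face $F$ let $\partial F$ be the closed walk in $G$ that goes once around $F$ and has $F$ on its left. It need not be simple.

Let $b$ be a corner with vertex $x$. Choose points $y,z$ on its two half-edges at the same very small distance from $x$. We call $xy$ and $xz$ the \emph{legs} of $b$, and the minimizing geodesic $yz$ its \emph{chord}. Together they bound a triangle $\Delta_b$ inside the corner and inside a small ball. To \emph{cut} the corner $b$ on a loop that runs along both legs in succession means to replace the legs by the chord. This strictly decreases the length.

\begin{Lem}\label{faces}
If $\partial F$ is shorter than $l$, then $S(\partial F)=\omega(F)$. If the loop obtained from $\partial F$ by cutting a corner $b$ of $F$ is shorter than $l$, then the value of $S$ on it is $\omega(F)-\omega(\Delta_b)$. On the reversed loops $S$ takes the opposite values.
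\end{Lem}

\begin{proof}
Push the loop slightly to its left. We get simple piecewise smooth loops in $F$ that converge to it uniformly and in length, so they eventually belong to $\Lambda$. By Proposition \ref{lift} and Stokes' theorem, $S$ assigns to each of them the integral of $\omega$ over the disc that it bounds in $F$. These integrals converge to $\omega(F)$ or to $\omega(F)-\omega(\Delta_b)$, respectively, and $S$ is continuous. The reversed loops are treated in the same way.
\end{proof}

\section{Splicing of loops in the absence of short periodic geodesics.}

We write $|\alpha|$ for the length of $\alpha$, $\bar\alpha$ for its reverse, and $\alpha*\beta$ for concatenation.

\begin{Lem}\label{add}
If loops $\alpha$ and $\beta$ start at the same point and $|\alpha|+|\beta|<l$, then $S(\alpha*\beta)=S(\alpha)+S(\beta)$.
\end{Lem}

\begin{proof}
On the space of such pairs the function
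\[
c(\alpha,\beta)=S(\alpha)+S(\beta)-S(\alpha*\beta)
\]
is continuous and integer-valued, hence locally constant. By (a) it is invariant under reparametrization, and it vanishes if one of the loops is constant.

Suppose that $c$ is not identically zero. Among the pairs with $c\neq0$ take a sequence that minimizes $|\alpha|+|\beta|$, with loops parametrized proportionally to arclength. By the Arzel\`a--Ascoli theorem and the lower semicontinuity of length, a subsequence converges to a pair $(\alpha,\beta)$ of total length less than $l$. This pair has $c\neq 0$ and realizes the minimum. Both loops are non-constant, and no uniformly close pair has smaller total length. So, after reparametrization, $\alpha$ and $\beta$ are geodesic loops. By the first variation formula the four unit vectors pointing along them from the base point satisfy
\[
u_1+u_2+u_3+u_4=0 .
\]

A non-zero vector in a plane is a sum of two unit vectors in at most one way, up to order. Therefore the $u_i$ split into two pairs of opposite vectors. According to the pairing, either $\alpha$ and $\beta$ are both periodic geodesics, or one of $\alpha*\beta$ and $\alpha*\bar\beta$ is a periodic geodesic. In each case \eqref{star} implies that $\alpha$ and $\beta$ miss $G$. They then lie in one face $F$, where $S$ is the integral of $\lambda_F$. This gives $c(\alpha,\beta)=0$, a contradiction.
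\end{proof}

Let $\mathcal E$ be a finite collection of oriented arcs such that at each point as many arcs start as end. An \emph{assembly} of $\mathcal E$ is a permutation $\tau$ of $\mathcal E$ such that $\tau(e)$ starts where $e$ ends, for all $e$. Assemblies exist, and each cycle of an assembly determines a loop up to the choice of the starting point.

\begin{Lem}\label{splice}
If the total length of $\mathcal E$ is less than $l$, then the sum of the values of $S$ on the loops of an assembly does not depend on the assembly.
\end{Lem}

\begin{proof}
For two assemblies $\tau,\tau'$ the permutation $\tau^{-1}\tau'$ preserves the terminal points of the arcs. So it is a product of transpositions of arcs with a common terminal point. Composing an assembly with such a transposition gives an assembly in which either one loop is split into two at that point, or two loops are merged into one. By Lemma \ref{add} and (a) the sum does not change.
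\end{proof}

We denote this sum by $S(\mathcal E)$.

\section{Periodic geodesics and nets on the $2$-sphere.}

In sections 4.1--4.3 we prove Theorem \ref{local} for $M=S^2$. The geodesic $\gamma$ is prime, since otherwise it would meet the shorter geodesic that it covers. Let $G$ be its image and $l$ its length. Then \eqref{star} holds, and the total length of the edges of $G$ is $l$.

All vertices of $G$ have even degree. So the faces can be coloured black and white in such a way that the two sides of each edge have different colours. Let $B$ and $W$ be the unions of the black and of the white faces. Then
\begin{equation}\label{total}
\omega(B)+\omega(W)=1 .
\end{equation}
Orient each edge so that $B$ is on its left. The boundaries of the black faces use each oriented edge exactly once. So do the reversed boundaries of the white faces.

\medskip
\noindent{\bf 4.1. Geodesics with more than one crossing.}
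Suppose that $\gamma$ is neither simple nor a figure eight. At a self-intersection of $\gamma$ all sectors are corners, and their colours alternate.

We claim that there are a black corner $b$ and a white corner $w$ with no common half-edge. If $\gamma$ has two points of self-intersection, take one corner at each of them. Otherwise the only vertex has at least six half-edges. Number them cyclically, and take the corner between the first and the second, and the corner between the fourth and the fifth.

Subdivide the edges so that the legs of $b$ and $w$ become four distinct oriented arcs. Let $\mathcal E_b$ be the collection of all resulting arcs, with the two legs of $b$ replaced by the correspondingly oriented chord. Define $\mathcal E_w$ in the same way, and let $\mathcal E_{bw}$ be obtained by making both replacements. Each of these three collections has total length less than $l$.

Assemble $\mathcal E_b$ along the boundaries of the black faces, and $\mathcal E_w$ along the reversed boundaries of the white faces. Lemma \ref{faces} gives
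\[
S(\mathcal E_b)=\omega(B)-\omega(\Delta_b),\qquad S(\mathcal E_w)=-\omega(W)+\omega(\Delta_w).
\]
Now take any assembly of $\mathcal E_{bw}$. If we restore the legs of $w$ in place of its chord, we get an assembly of $\mathcal E_b$. If instead we restore the legs of $b$, we get an assembly of $\mathcal E_w$. The triangle $\Delta_b$ lies to the left of its legs, and $\Delta_w$ lies to the right of its legs. By (b) and Lemma \ref{splice},
\[
S(\mathcal E_b)+\omega(\Delta_w)=S(\mathcal E_{bw})=S(\mathcal E_w)-\omega(\Delta_b).
\]
Hence $\omega(B)=-\omega(W)$, which contradicts \eqref{total}.

\medskip
\noindent{\bf 4.2. Figure eights.}
Let $\gamma$ be a figure eight. Then $G$ has two edges and three faces. Choose the colouring with two black faces. Their boundaries are the oriented edges $\alpha$ and $\beta$, and $\alpha*\beta$ is the reversed boundary of the white face.

Suppose that closed curves $\gamma_j$ of length less than $l$ converge to $\gamma$ in $C^1$. The transverse crossing persists. So for large $j$ it splits $\gamma_j$ into loops $\alpha_j,\beta_j$, which can be oriented and parametrized so that they converge uniformly to $\alpha,\beta$. By Lemmas \ref{add} and \ref{faces},
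\[
S(\alpha_j*\beta_j)=S(\alpha_j)+S(\beta_j)\longrightarrow S(\alpha)+S(\beta)=\omega(B).
\]

Let $w$ be the white corner between the end of $\alpha$ and the beginning of $\beta$. Let $I$ be the parameter interval on which $\alpha*\beta$ runs along its legs. Replace the restrictions of $\alpha*\beta$ and of $\alpha_j*\beta_j$ to $I$ by their chords, and call the resulting loops $\sigma$ and $\sigma_j$. Then $\sigma_j\to\sigma$ in $\Lambda$. By (b), $S(\sigma_j)-S(\alpha_j*\beta_j)\to\omega(\Delta_w)$. Therefore $S(\sigma)=\omega(B)+\omega(\Delta_w)$.

On the other hand, $S(\sigma)=-\omega(W)+\omega(\Delta_w)$ by Lemma \ref{faces}. This contradicts \eqref{total}. So $\gamma$ is a local minimum of the length.

\medskip
\noindent{\bf 4.3. Simple geodesics.}
Suppose that $\gamma$ is simple and has index at least two. Orient it as the boundary of $B$, and let $\nu$ be the unit normal pointing into $B$. Let $\varphi_1>0$ and $\varphi_2$ be the first two orthonormal periodic eigenfunctions of the Jacobi operator of $\gamma$. Both eigenvalues are negative. So for small $\epsilon>0$ all the curves
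\[
\gamma_\theta=\exp_\gamma\big(\epsilon(\varphi_1\cos\theta+\varphi_2\sin\theta)\nu\big),\qquad\theta\in[0,\pi],
\]
belong to $\Lambda$.

The curve $\gamma_0$ lies in $B$, and $\gamma_\pi$ lies in $W$. By Proposition \ref{lift}, $S(\gamma_0)\to\omega(B)$ and $S(\gamma_\pi)\to-\omega(W)$ as $\epsilon\to0$. Let $\lambda$ be a primitive of $\omega$ on the complement of a point not on $\gamma$. Then $\theta\mapsto\int_{\gamma_\theta}\lambda$ is a continuous lift of $H$, and hence
\[
S(\gamma_0)-S(\gamma_\pi)=\int_{\gamma_0}\lambda-\int_{\gamma_\pi}\lambda\longrightarrow0 .
\]
Again this contradicts \eqref{total}. Theorem \ref{local} is proven for the sphere.

\medskip
\noindent{\bf 4.4. Arbitrary convex graphs.}
Let $|G|$ denote the total length of the edges of $G$.

\begin{Pro}\label{graph}
If a convex graph $G$ on a Riemannian $2$-sphere has a corner, then \eqref{star} fails for $l=2|G|$.
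\end{Pro}

\begin{proof}
Suppose that \eqref{star} holds. Subdivide the edges at the ends of the legs of a corner $b$. Together the boundaries of all faces use each arc once in each direction. Cut the corner $b$ on the boundary of its face, and let $\mathcal E$ be the resulting collection of oriented arcs. Its total length is less than $l$, and $S(\mathcal E)=1-\omega(\Delta_b)$ by Lemma \ref{faces}.

There is another assembly of $\mathcal E$. The chord and the remaining copies of the two legs form the reversed boundary of $\Delta_b$, and every other arc forms a loop with its own reverse. By Proposition \ref{lift} and (a), this assembly gives $S(\mathcal E)=-\omega(\Delta_b)$. This contradicts Lemma \ref{splice}.
\end{proof}

\section{Periodic geodesics and nets on other surfaces.}

\begin{Lem}\label{reduce}
Let $G$ be a convex graph on a complete Riemannian surface $M$ such that \eqref{star} holds. Assume that every simple closed curve in $G$ is freely homotopic in $M$ to a loop of length less than $l$. Then a neighbourhood of $G$ embeds, preserving the Riemannian metric, into a Riemannian $2$-sphere in which \eqref{star} still holds.
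\end{Lem}

\begin{proof}
Let $\tilde M$ be the covering of $M$ that corresponds to the image of $\pi_1(G)$. It is complete, and $G$ lifts homeomorphically to a graph $\tilde G\subset\tilde M$. The projection is injective on $\tilde G$, and hence on a neighbourhood of $\tilde G$. Periodic geodesics project to periodic geodesics of the same length, so \eqref{star} holds for $\tilde G$.

The group $H_1(\tilde M;\mathbb Z_2)$ is generated by simple closed curves in $\tilde G$. Suppose that two of them, $\sigma$ and $\sigma'$, possibly equal, have odd intersection number. Then every loop freely homotopic to $\sigma$ is non-contractible and meets the compact set $\sigma'$. By completeness and the Arzel\`a--Ascoli theorem there is a shortest such loop. It is a periodic geodesic that meets $\tilde G$. It is shorter than $l$, because the homotopy in the hypothesis lifts to $\tilde M$. This contradicts \eqref{star}.

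So the mod $2$ intersection form of $\tilde M$ vanishes. Let $\Sigma\subset\tilde M$ be a compact connected subsurface whose interior contains the $l$-neighbourhood of $\tilde G$. It contains no M\"obius bands and no handles. Attaching discs along its boundary and extending the metric over them, we obtain a Riemannian $2$-sphere. A loop on this sphere that meets $\tilde G$ and is shorter than $l$ cannot reach $\partial\Sigma$. Hence \eqref{star} holds on the sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
As before, $\gamma$ is prime. Let $G$ be its image and $l$ its length. If $\gamma$ is simple and has index zero, then (i) holds. If it is simple and has positive index, then it is homotopic to a shorter loop. If it is not simple, then each simple closed curve in $G$ omits an edge, and so is shorter than $l$. In the last two cases Lemma \ref{reduce} applies. The conclusions (i) and (ii) depend only on a neighbourhood of $G$, so they follow from sections 4.1--4.3.
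\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Theorem \ref{local}. Suppose that $\gamma$ is a figure eight of length $l$ with image $G$. By Lemma \ref{reduce} a neighbourhood of $G$ embeds in $S^2$. So a regular neighbourhood of $G$ is a sphere with three holes, whose boundary circles follow the loops $\alpha$, $\beta$ and $\alpha*\beta$ of section 4.2.

Cut $M$ along $G$. We get a compact, possibly disconnected, surface with three boundary circles. Each of them is piecewise geodesic, has length at most $l$, and has a corner. All interior angles at the vertices are less than $\pi$, so the cut surface is locally convex.

Suppose that a component $F$ of the cut surface is not a disc. Then a boundary circle of $F$ is not contractible in $F$. A shortest loop in its free homotopy class in $F$ is shorter than $l$, because we can cut a corner. By local convexity this loop is a periodic geodesic of $M$, which is impossible. So there are three components, all of them discs, and $M$ is a sphere.
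\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{nets}]
Let $G$ be the underlying graph of the net, so that $|G|\leq N$. If $G$ has no corners, then it is itself a simple periodic geodesic, and we are done. Otherwise put $l=2|G|$. Every simple closed curve in $G$ is shorter than $l$. If \eqref{star} held, then Lemma \ref{reduce} would give a contradiction with Proposition \ref{graph}. So $G$ meets a periodic geodesic of length less than $2|G|\leq2N$.
\end{proof}

\section{Spheres of revolution with conical tips.}

\noindent{\bf 6.1. The metrics.}
Fix $\epsilon\in(0,\frac1{10})$ and $k\in(0,1)$, and put $\eta=k\epsilon/10$. Choose a smooth even function $f$ on $[-\frac\pi2,\frac\pi2]$ with the following properties:

\smallskip
\noindent 1) $f(t)=\cos t$ for $|t|\leq\frac\pi2-\epsilon$, and $f(t)=\frac\pi2-t$ near $t=\frac\pi2$;

\noindent 2) $f'(t)<0$ for all $t>0$;

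\noindent 3) $f'(t)=-k$ whenever $t>0$ and $\frac\eta3\leq f(t)\leq2\eta$.
\smallskip

\noindent This is possible because $2\eta<\sin\epsilon$ and the interval in 3) has length $\epsilon/6$. Then $dt^2+f(t)^2d\theta^2$ is a smooth metric on $S^2$. It is round outside two polar caps of radius $\epsilon$, and each cap contains a piece of a flat cone of angle $2\pi k$.

We claim that every periodic geodesic has length at least $2\pi-4\epsilon$. Along a unit speed geodesic the Clairaut integral $J=f^2|\dot\theta|$ is constant. If $J=0$ or $J=1$, the geodesic is a meridian circle or the equator, and has length $2\pi$. If $0<J<1$, then by 2) the coordinate $t$ oscillates between $-t_J$ and $t_J$, where $t_J>0$ and $f(t_J)=J$. For $t_J\leq\frac\pi2-\epsilon$ the geodesic is a great circle of the round part. Otherwise one full oscillation has length at least $4t_J>2\pi-4\epsilon$.

\medskip
\noindent{\bf 6.2. Proof of the second assertion of Theorem \ref{nets}.}
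Take $k=\frac16$, so that the cone angle is $\frac\pi3$. Let $p$ and $p'$ be the two points of one meridian at which $f=\eta$. The distance from $p$ to the apex of the extended cone is $s=\eta/k=\epsilon/10$.

Cut this cone along the meridian and unfold it. The apex and the two copies of $p$ form an equilateral triangle. The side opposite the apex gives a simple geodesic loop at $p$ of length $s$. It stays in the region $\frac{\sqrt3}2\eta\leq f\leq\eta$, where our metric is conical. Both of its ends make the angle $\frac\pi3$ with the direction to the pole, on opposite sides. So their unit tangent vectors add up to the unit vector pointing to the pole.

Therefore this loop, the symmetric loop at $p'$, and the arc of the meridian from $p$ to $p'$ form a geodesic net. Its length is less than $\pi+\epsilon$. It remains to note that $(2\pi-4\epsilon)/(\pi+\epsilon)\to2$ as $\epsilon\to0$. \qed

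\medskip
\noindent{\bf 6.3. Proof of Theorem \ref{nogap}.}
Take $k=\frac1{2m}$. During one full oscillation a geodesic with $0<J<1$ turns around the axis by the angle
\[
\Theta(J)=4\int_0^{t_J}\frac{J\,dt}{f\sqrt{f^2-J^2}} .
\]
This function is continuous by 2), and it equals $2\pi$ for $J\geq\sin\epsilon$. For $J=\eta/2$ the region $J\leq f\leq2J$ alone contributes
\[
\frac4k\int_J^{2J}\frac{J\,df}{f\sqrt{f^2-J^2}}=\frac{4\pi}{3k}>2\pi m .
\]
So $\Theta(J)=2\pi m$ for some $J<\sin\epsilon$. The corresponding geodesic closes up after one oscillation, and thus is prime.

It consists of two arcs on which $t$ is monotone. As $t$ decreases from $t_J$ to $-t_J$, the difference of the values of $\theta$ on these arcs increases strictly from $0$ to $2\pi m$. So there are exactly $m-1$ double points.

Outside the caps the geodesic consists of two arcs of great circles, each shorter than $\pi$. Inside the caps its length is at most $\int|dt|+\int f\,|d\theta|\leq4\epsilon+2\pi m\epsilon$. Together with section 6.1, this proves the theorem when $\epsilon$ is small enough. \qed

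\section{Concluding remarks.}

By Theorems \ref{main} and \ref{local}, a shortest periodic geodesic on a closed surface belongs to one of three types: simple of index zero, simple of index one, or a figure eight of index zero. All three occur already on the $2$-sphere. Examples are the waist of a dumbbell with a thin neck, a great circle of the round sphere, and the figure eight on the three-legged sphere mentioned in section 1.

If the curvature of an orientable surface has positive integral along a periodic geodesic, then the variation by the unit normal field decreases its length. So on a $2$-sphere a shortest periodic geodesic is simple as soon as the integral of the curvature along it is positive. For metrics of positive curvature this gives back the theorem of Calabi and Cao.

\begin{thebibliography}{MSS}

\bibitem[CC]{CC} E. Calabi, J. Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. 36 (1992), 517--549.

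\bibitem[CM]{CM} O. Chodosh, C. Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. Inst. Hautes \'Etudes Sci. 137 (2023), 245--342.

\bibitem[Cr]{Cr} C. B. Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. 27 (1988), 1--21.

\bibitem[MSS]{MSS} J. Marx-Kuo, L. Sarnataro, D. Stryker, \emph{Index, intersections, and multiplicity of min-max geodesics}, preprint, 2024.

\bibitem[NR]{NR} A. Nabutovsky, R. Rotman, \emph{The length of the shortest closed geodesic on a $2$-dimensional sphere}, Int. Math. Res. Not. 2002, no. 23, 1211--1222.

\bibitem[R]{R} R. Rotman, \emph{The length of a shortest closed geodesic and the area of a $2$-dimensional sphere}, Proc. Amer. Math. Soc. 134 (2006), 3041--3047.

\bibitem[Sa]{Sa} S. Sabourau, \emph{Filling radius and short closed geodesics of the $2$-sphere}, Bull. Soc. Math. France 132 (2004), 105--136.

\bibitem[So]{So} A. Song, \emph{Embeddedness of least area minimal hypersurfaces}, J. Differential Geom. 110 (2018), 345--377.

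\end{thebibliography}

\end{document}
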